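\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\bs}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fd}{\mathfrak d}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm U}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}

\title{Monopoles with two spinors\\ and exotic $4$--manifolds with even $b^+$}
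\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define a $\Z/2$--valued invariant of smooth $4$--manifolds as the Arf invariant of a $2$--dimensional moduli space of $\SU(2)\times\U(1)$ monopoles. We compute it for sums of two spin symplectic manifolds along $\RP$. As an application we prove that $a\CP\#b\bCP$ has infinitely many smooth structures for all but finitely many pairs $(a,b)$ with $\min(a,b)\neq0,2,4$.
\end{abstract}

\section{Introduction}

A basic problem of $4$--dimensional topology is whether every closed, simply connected smooth $4$--manifold admits infinitely many smooth structures. By the theorems of Donaldson and Freedman, the non-spin manifolds in question are homeomorphic to
\[X_{a,b}=a\CP\,\#\,b\bCP.\]
The Donaldson and Seiberg--Witten invariants give a great deal of information when $a$ is odd, but they vanish when $a$ is even. For even $a>0$ the main tool has been the invariant of Bauer and Furuta \cite{BF}. Bauer \cite{Ba} considered connected sums of manifolds with $b^+\equiv3\bmod4$ and odd Seiberg--Witten invariant. He showed that the invariant of the sum is non-zero for two or three summands, and for four summands when $b^+\equiv4\bmod8$, and that it is zero for all other such sums. This yields exotic structures for $a=6,10,14,\dots$ and $a=12,20,28,\dots$, but none when $a$ is divisible by $8$.

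The congruences arise as follows. The moduli space of a sum of two manifolds is a circle of gluing parameters, and the invariant records its spin structure. This is non-trivial only if the Dirac operator has even index on both summands, and that index is determined by $b^+$. In this paper we use equations with gauge group $\SU(2)\times\U(1)$ and two spinors, for which the Dirac index can be changed by twisting. The gluing parameter of an ordinary connected sum is then $4$--dimensional, which is of no use to us. We therefore glue along $\RP$, where a non-central flat connection cuts the gluing parameter down to a $2$--torus. For a suitable twisting this torus has Arf invariant $1$.

The technique of stretching a neck of positive scalar curvature is the one by which Fr\o yshov \cite{Fr} proved vanishing theorems for the Seiberg--Witten and Bauer--Furuta invariants. From that paper we take the systematic use of pointwise bounds on the spinors, and the device of a weight which increases monotonically along the neck. Non-abelian monopoles go back to Pidstrigach--Tyurin \cite{PT}; see also Feehan--Leness \cite{FL}. Equations with gauge group $\SU(2)\times\U(1)$ and two spinors were recently used by He--Li--Wang \cite{HLW} to prove the simple type conjecture; we will not need their results. Torsion invariants for even $b^+$ were first defined by Fintushel--Stern \cite{FS1} using instantons, and spin structures on Seiberg--Witten moduli spaces were studied by Sasahira \cite{Sa}.

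\subsection{Smooth structures}

\begin{thm}\label{main}
The manifold $X_{a,b}$ admits infinitely many pairwise non-diffeomorphic smooth structures in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $a\ge6$ is even and $b\ge a+30$;
\item[\rm(ii)] $a,b\ge a_0$, where $a_0$ is a universal constant.
\end{enumerate}
\end{thm}

As far as we know, not a single exotic structure on $X_{a,b}$ was known when $a$ is a positive multiple of $8$ and $b$ is either another such multiple or large compared with $a$. Together with the known results for odd $a$, the theorem gives:

\begin{cor}\label{cor}
Apart from finitely many homeomorphism types, every closed, simply connected, non-spin smooth $4$--manifold with $\min(b^+,b^-)\notin\{0,2,4\}$ admits infinitely many smooth structures.
\end{cor}

The definite case has been treated by Akhmedov--Park \cite{AP} on the basis of the recently announced exotic $4$--spheres \cite{OAI}. Our method does not reach $b^+=2$ or $4$, and the manifolds it produces are never spin.

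\subsection{The invariant}

Let $X$ be a closed, oriented, simply connected smooth $4$--manifold with signature $\sigma$. By a \emph{datum} $\fd$ on $X$ we mean a spin$^c$ structure with spin bundles $\bs^\pm$, a Hermitian bundle $E$ of rank $2$, and a Hermitian line bundle $L$. Set $\mathcal L=\det\bs^+\otimes\det E$ and
\[\lambda=c_1(\mathcal L),\qquad \ell=c_1(L),\qquad p=c_1(E)^2-4c_2(E).\]
The Dirac operators on $\bs^+\otimes E$ and $\bs^+\otimes E\otimes L$ have complex indices
\[n=\tfrac14(\lambda^2+p-\sigma),\qquad n'=\tfrac14\big((\lambda+2\ell)^2+p-\sigma\big),\]
and the moduli space defined in Section~\ref{sec:moduli} has expected dimension
\[d=-2p-4(1+b^+)+2n+2n'.\]
We consider the following conditions on $\fd$:
\begin{enumerate}
\item[(A1)] $d=2$.
\item[(A2)] $p>0$ and $n,n'\ge3$.
\item[(A3)] $\lambda+\ell$ and $n'$ are divisible by $2$, and $\lambda$ is not.
\end{enumerate}

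\begin{thm}\label{inv}
If {\rm(A1)--(A3)} hold then for generic parameters the moduli space is a closed surface with a natural spin structure. Its Arf invariant $\Arf(X,\fd)\in\Z/2$ depends only on the oriented smooth manifold $X$ and on $\fd$.
\end{thm}

\subsection{Sums along $(-2)$--spheres}\label{intro:sums}

For $i=1,2$ let $X_i$ be a closed, simply connected, spin symplectic $4$--manifold with $b^+>1$ and canonical class $K_i$. Let $S_i\subset X_i$ be a symplectic sphere of square $-2$, and assume that $X_1\setminus S_1$ is simply connected. Replacing a neighbourhood of $S_i$ by a ball in $\C^2/\pm1$ gives a symplectic orbifold $(O_i,\omega_i)$ with one singular point $o_i$. We allow $\omega_i$ to be deformed away from $o_i$, and also to be replaced by $-\omega_i$, in which case $K_i$ is replaced by $-K_i$.

Remove a small ball around each $o_i$ and glue the boundaries by an orientation reversing isometry of $\RP$. The result $X_0$ is simply connected, and
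\begin{equation}\label{betti}
b^+(X_0)=b^+(X_1)+b^+(X_2),\qquad \sigma(X_0)=\sigma(X_1)+\sigma(X_2)+2.
\end{equation}
Since $\sigma(X_0)\equiv2\bmod16$, the intersection form is odd. It contains the lattice $\Gamma=S_1^\perp\oplus S_2^\perp$ with index $2$. Fix $k\ge0$ and set
\[X=X_0\,\#\,k\bCP.\]
Let $e$ be the sum of the $k$ exceptional classes. Suppose we are given $y_i\in H^2(X_i;\Z)$ satisfying
\begin{enumerate}
\item[(B)] $y_i\cdot S_i=1$ and $y_i^2\equiv K_i\cdot y_i\bmod4$ for $i=1,2$.
\end{enumerate}
Set $P_i=y_i+\frac12S_i$, which is orthogonal to $S_i$, and write $P=P_1+P_2$ and $K=K_1+K_2$.

\begin{thm}\label{nonvan}
There is a datum $\fd$ on $X$ which satisfies {\rm(A1)}, {\rm(A3)} and
\[\lambda=P-K+e,\qquad\ell=-P-e,\qquad p=P^2.\]
Moreover, there is a constant $C$, depending only on the two symplectic orbifolds, such that if {\rm(A2)} holds and $P_i\cdot[\omega_i]\ge C$ for $i=1,2$, then $\Arf(X,\fd)=1$.
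\end{thm}

\subsection{Outline}

Section~\ref{sec:moduli} introduces the equations and deals with compactness and transversality. Section~\ref{sec:spin} contains the proof of Theorem~\ref{inv} and a genus bound. In Section~\ref{sec:orb} we adapt an argument of Taubes to solve the equations over a symplectic orbifold. Theorem~\ref{nonvan} is proved in Section~\ref{sec:neck}, and Theorem~\ref{main} in Section~\ref{sec:proofs}. An appendix constructs the spin symplectic manifolds that we need.

\section{Moduli spaces}\label{sec:moduli}

\subsection{The quadratic maps}

Give $X$ a Riemannian metric and set
\[V^\pm=(\bs^\pm\otimes E)\oplus(\bs^\pm\otimes E\otimes L),\qquad\g=\su(E)\oplus i\R.\]
Elements of $V^+$ are written $\Theta=(\Phi,\Psi)$. The group $G=\SU(2)\times\U(1)$ acts on each fibre, the first factor through $E$ and the second through $L$. Inner products are real unless otherwise stated. Define $\mu(\Phi)\in\Lambda^+\otimes\su(E)$ and $q(\Phi)\in i\Lambda^+$ by
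\[\la\mu(\Phi),F\ra=\la F\Phi,\Phi\ra,\qquad\la q(\Phi),\gamma\ra=\la\gamma\Phi,\Phi\ra,\]
where forms act by Clifford multiplication. Define $\mu(\Psi)$ and $q(\Psi)$ in the same way, and put $\mu(\Theta)=\mu(\Phi)+\mu(\Psi)$.

\begin{lemma}\label{alg}
Let $x\in X$ and $\zeta\in i\Lambda^+_x$, and consider the equations $\mu(\Theta)=0$, $q(\Psi)=\zeta$ in $V^+_x$. If $\zeta=0$ then the only solution is $0$. If $\zeta\ne0$ then the solutions form two free $G$--orbits $Z_\pm$, which are cut out transversely. On $Z_\pm$ one has $q(\Phi)=\pm\zeta$ and $|\Phi|=|\Psi|$.
\end{lemma}

\begin{proof}
After choosing unit vectors in $\mathcal L_x$ and $L_x$ we can identify both summands of $V_x^+$ with $\mathbb H\otimes_\R\C$. Here $\Lambda^+$ acts by left and $\su(E)$ by right multiplication with imaginary quaternions. Write $\Phi=\phi_1+i\phi_2$ and $\Psi=\phi_3+i\phi_4$. Up to non-zero constant factors, $\mu(\Theta)$ is the trace-free part of $\sum\phi_j\otimes\phi_j$, while $q(\Phi)$ and $q(\Psi)$ are the self-dual parts of $\phi_1\wedge\phi_2$ and $\phi_3\wedge\phi_4$. Thus $\mu(\Theta)=0$ means that the $\phi_j$ are orthogonal and of equal length. This length is determined by $|\zeta|$ and vanishes if $\zeta=0$.

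Let $\zeta\ne0$. For either orientation, the frames with $q(\Psi)=\zeta$ form a copy of $\U(2)$, and the orientation determines the sign in $q(\Phi)=\pm\zeta$. The group $G$ acts freely on each copy, hence transitively. The map $\mu$ is a submersion at every frame. By rotating and scaling the frame one sees that $q(\Psi)$ is a submersion on $\mu^{-1}(0)\setminus0$.
\end{proof}

We regard $\Psi$ as a $2\times2$ matrix and set
\[\Xi=\{\Theta:\Phi=0,\ \det\Psi=0\}.\]
Solutions with values in $\Xi$ would be awkward in the transversality theory, so we switch off $\mu$ there. Fix a smooth non-decreasing function $\chi_0$ on $[0,\infty)$ which vanishes only at $0$ and equals $1$ on $[\frac1{100},\infty)$. Set
\[\kappa(\Theta)=\chi_0\left(\frac{|\Phi|^4+|\det\Psi|^2}{1+|\Theta|^4}\right).\]
Then $\kappa^{-1}(0)=\Xi$, the function $\kappa$ is non-decreasing along rays, and $\kappa\mu$ has bounded second derivatives. Moreover, there are universal constants $c,C>0$ such that
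\begin{equation}\label{coercive}
\kappa(\Theta)|\mu(\Theta)|^2+|q(\Psi)|^2\ge c|\Theta|^4-C.
\end{equation}
Where $\kappa=1$ this follows from Lemma~\ref{alg} by homogeneity. Where $\kappa<1$ and $|\Theta|\ge1$ we have $|\Phi|^4+|\det\Psi|^2\le|\Theta|^4/50$, and \eqref{coercive} holds because $|q(\Psi)|^2$ is a positive multiple of $|\Psi|^4-4|\det\Psi|^2$.

\subsection{The equations}

Fix a connection in $\mathcal L$. A \emph{configuration} is a triple $(A,B,\Theta)$, where $A$ is an $\mathrm{SO}(3)$ connection in $\su(E)$, $B$ is a unitary connection in $L$, and $\Theta$ is a section of $V^+$. These connections determine a Dirac operator $D$ from $V^+$ to $V^-$. The gauge group is $\mathcal G=\mathcal G_E\times\mathrm{Map}(X,\U(1))$, where $\mathcal G_E$ consists of the unitary automorphisms of $E$ of determinant $1$. We use $L^5_1$ configurations and $L^5_2$ gauge transformations. The equations are
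\begin{equation}\label{eqs}
\begin{aligned}
F_A^+&=\kappa(\Theta)\mu(\Theta)+h_0(\Theta),\\
F_B^+&=q(\Psi)+h_1(\Theta),\\
D\Theta&=h_2(\Theta).
\end{aligned}
\end{equation}
Here the \emph{perturbation} $h=(h_0,h_1,h_2)$ is a smooth, fibre preserving, $G$--equivariant map $V^+\to(\Lambda^+\otimes\g)\oplus V^-$ with the following properties:
\begin{enumerate}
\item[(P1)] $h$ and its fibre derivative are bounded, and its horizontal derivative is bounded by a multiple of $1+|\Theta|$.
\item[(P2)] $h_0=0$ on $\Xi$.
\end{enumerate}
By equivariance the horizontal derivative does not depend on $A$ or $B$. The metric, the connection in $\mathcal L$, and $h$ are called the \emph{parameters}. Solutions of \eqref{eqs} are called \emph{monopoles}, and $M(\fd)$ denotes the space of monopoles modulo $\mathcal G$.

Let $\fd_j$ be the datum obtained from $\fd$ by lowering $c_2(E)$ by $j$. This changes $p,n,n',d$ into $p+4j$, $n+j$, $n'+j$, $d-4j$. Because $h$ is equivariant, it defines a perturbation for every $\fd_j$.

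\subsection{Compactness}

\begin{prop}\label{compact}
Consider a sequence of monopoles for $\fd$ whose parameters converge in $C^\infty$ over compact sets, with uniform bounds in {\rm(P1)}. Then a subsequence converges modulo gauge, in $C^\infty$ away from a finite subset of $X$, to a monopole for some $\fd_j$ with $j\ge0$. If $j=0$ then the subsequence converges over all of $X$.
\end{prop}

\begin{proof}
Let $s$ be the scalar curvature. For any monopole the Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\tfrac12\Delta|\Theta|^2+|\nabla\Theta|^2+\kappa|\mu|^2+|q(\Psi)|^2\le C(|s|+|F_{\mathcal L}^+|+|h|)|\Theta|^2+|D(h_2(\Theta))|\,|\Theta|.
\end{equation}
By (P1) we have $|D(h_2(\Theta))|\le C(1+|\Theta|+|\nabla\Theta|)$. Hence \eqref{coercive} and the maximum principle give a pointwise bound on $\Theta$, and so on $F_A^+$ and $F_B^+$. By the Chern--Weil formula both curvatures are bounded in $L^2$.

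After passing to a subsequence, the energy of $A$ concentrates at only finitely many points. Near any other point we use Coulomb gauges \cite{U1}; for $B$ this requires no smallness. The bound on the self-dual curvature gives $L^r_1$ bounds for all $r$, and bootstrapping gives $C^\infty$ bounds. Patching gauges as in \cite[Section~4.4]{DK}, we obtain a limit away from the finite set.

A connection over a punctured $4$--ball with small $L^2$ curvature has an $L^2_1$ connection form over the whole ball, in a suitable gauge \cite{U2}. We may take this to be a Coulomb gauge. Since $F^+$ is bounded, the connection form lies in $L^r_1$ for all $r$. The bounded spinor satisfies its equation weakly across the puncture, and bootstrapping shows that the limit extends smoothly. The classes $\lambda$ and $\ell$ are unchanged. Because $F_A^+$ is bounded, all lost energy is anti-self-dual. So $p$ can only increase, and it does increase if there is a concentration point.
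\end{proof}

\subsection{Transversality}

We call parameters \emph{regular} if there are no monopoles for $\fd_j$ with $j\ge1$, and if every monopole for $\fd$ has $\Phi\not\equiv0$, $\Psi\not\equiv0$ and surjective linearization. Regular paths of parameters are defined similarly, with the derivative along the path included in the linearization.

\begin{prop}\label{transv}
Suppose {\rm(A1)} and {\rm(A2)} hold. Then any parameters can be made regular by an arbitrarily small change of $h$, and any two regular choices are joined by a regular path.
\end{prop}

\begin{proof}
The elements $(-1,-1)$ and $(1,-1)$ of $G$ change the sign of $\Phi$ and of $\Psi$ respectively. Hence the first component of $h_2$ vanishes where $\Phi=0$, and the second where $\Psi=0$. Each spinor of a monopole therefore satisfies a linear Dirac equation with smooth coefficients. By unique continuation \cite{Ar} it either vanishes identically or is non-zero on a dense open set.

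If a monopole for $\fd_j$ takes values in $\Xi$ then $F_A^+=0$ by (P2), which is impossible because $p+4j>0$. This leaves three types of monopoles:
\[\begin{array}{lcl}
\text{type}&\text{stabilizer}&\text{expected dimension}\\
\Phi\not\equiv0,\ \Psi\not\equiv0&1&2-4j\\
\Phi\not\equiv0,\ \Psi\equiv0&1\times\U(1)&3-6j-2n'\\
\Phi\equiv0,\ \det\Psi\not\equiv0&\{\pm(1,1)\}&2-6j-2n.
\end{array}\]
In the last two cases we omit the vanishing spinor and its equation. In every case there is a ball in $X$ on which $\Theta(x)\notin\Xi$ and the stabilizer of $\Theta(x)$ in $G$ is the listed group. This group acts trivially on the values of the remaining equations. Hence any section of the target bundle supported in that ball has the form $h(\Theta)$ for a compactly supported perturbation $h$.

It follows that an element of the cokernel which is orthogonal to all variations of $h$ vanishes on a ball. It lies in the kernel of the adjoint of the gauge-fixed linearization, an operator of Dirac type, so it is zero by unique continuation. Now apply the Sard--Smale theorem, using a Banach space of weighted $\ell^1$ sums of a countable dense set of compactly supported perturbations. We find that generically, and along generic paths, the monopoles of each type form a manifold of the expected dimension. All dimensions in the table are at most $-2$, except that of the first type with $j=0$.
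\end{proof}

\section{The Arf invariant}\label{sec:spin}

\subsection{The index bundle}\label{subsec:index}

Let $\mathcal B\simeq B\mathcal G$ be the homotopy quotient of the configuration space by $\mathcal G$. The linearization of \eqref{eqs}, together with the adjoint of the infinitesimal action, is an equivariant family of Fredholm operators. It defines a virtual real vector bundle $\Ind$ over $\mathcal B$.

Along a family of configurations with trivial stabilizer, the adjoint may be replaced by any gauge fixing operator whose composite with the infinitesimal action is invertible. Indeed, such operators can be normalized to be left inverses of the action, and they then form a convex set.

The first assertion below is a variant of a result of Akbulut--Mrowka--Ruan \cite{AMR}.

\begin{prop}\label{w2}
If {\rm(A3)} holds then $\mathcal B$ is simply connected and $w_2(\Ind)=0$.
\end{prop}

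\begin{proof}
A map $S^2\to\mathcal B$ is given by bundles $\mathbb E$ and $\mathbb L$ over $S^2\times X$, where $\det\mathbb E$ is pulled back from $X$. Let $w$ generate $H^2(S^2)$ and write
\[c_2(\mathbb E)=c_2(E)+wx,\qquad c_1(\mathbb L)=\ell+mw,\]
with $x\in H^2(X;\Z)$ and $m\in\Z$. By the index theorem, the two families of Dirac operators have index bundles of degree
\begin{equation}\label{degrees}
-\tfrac12\lambda\cdot x\qquad\text{and}\qquad mn'-\tfrac12(\lambda+2\ell)\cdot x.
\end{equation}
In particular, $\lambda\cdot x$ is even.

Up to homotopy, $X$ is a wedge $W$ of $2$--spheres with one $4$--cell attached. The group $\mathcal G_{E|W}$ is connected, and there is an exact sequence
\[\pi_1\mathcal G_E\to\pi_1\mathcal G_{E|W}\to\pi_4(\SU(2))\to\pi_0\mathcal G_E\to0.\]
Every $x\in H^2(X;\Z)$ arises from a loop in $\mathcal G_{E|W}$. By (A3) we can choose $x$ with $\lambda\cdot x$ odd, and then the loop does not lift to $\mathcal G_E$. Since $\pi_4(\SU(2))=\Z/2$, the group $\mathcal G_E$ is connected. So is $\mathrm{Map}(X,\U(1))$, hence $\pi_1\mathcal B=1$.

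It now suffices to evaluate $w_2$ on spheres. The sum of the degrees \eqref{degrees} is $mn'-(\lambda+\ell)\cdot x$, which is even by (A3). The operator $d^*+d^+$ on imaginary forms is constant in the family. It remains to consider $d^*+d^+$ coupled to $\su(\mathbb E)$. Since $\mathbb E$ is trivial over $S^2\times\{\text{point}\}$, excision allows us to replace $X$ by $X\#\CP$. We may therefore assume that $b^+$ is odd, so that $X$ is almost complex. The family is then homotopic to the complex family $\bar\partial^*+\bar\partial$ coupled to $\su(\mathbb E)\otimes\C$. Its index bundle has degree $\pm2c_1(X)\cdot x$, which is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inv}]
Choose an orientation of $\Ind$. By Proposition~\ref{w2} it then has a unique spin structure. For regular parameters, Propositions~\ref{compact} and \ref{transv} show that $M(\fd)$ is a closed surface whose tangent bundle is stably the pull-back of $\Ind$. It thus inherits a spin structure. A regular path gives a compact spin cobordism. The Arf invariant is an invariant of spin cobordism and does not depend on the orientation.
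\end{proof}

\subsection{A genus bound}

The following is a crude form of the argument of Kronheimer--Mrowka \cite{KM}.

\begin{prop}\label{genus}
There is a universal constant $C$ with the following property. If $\Arf(X,\fd)=1$ and $\Sigma\subset X$ is a closed, connected, oriented surface of genus $g$ and square zero, then
\[|\ell\cdot\Sigma|\le C(1+g+|\lambda\cdot\Sigma|).\]
\end{prop}

\begin{proof}
For every metric and every connection in $\mathcal L$, Propositions~\ref{compact} and \ref{transv} provide a monopole with $h=0$ for some $\fd_j$. Insert a neck $[0,T]\times S^1\times\Sigma$ along the boundary of a tubular neighbourhood of $\Sigma$. Here $S^1$ has length $1$, and $\Sigma$ has area $1$ and constant curvature. On the neck let $F_{\mathcal L}$ be a constant multiple of the area form of $\Sigma$. Integrating \eqref{weitz} and using \eqref{coercive} we get
\[\int_X|\Theta|^4\le C\int_X(1+s^2+|F_{\mathcal L}|^2).\]
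Hence, as $T\to\infty$,
\[4\pi^2(\ell\cdot\Sigma)^2\,T\le\|F_B\|_2^2=2\|F_B^+\|_2^2+O(1)\le C(1+g+|\lambda\cdot\Sigma|)^2\,T+O(1).\qedhere\]
\end{proof}

\section{Monopoles over symplectic orbifolds}\label{sec:orb}

Let $(O,\omega)$ be a closed, connected symplectic $4$--orbifold with a single singular point $o$, modelled on $\C^2/\pm1$. After scaling $\omega$ we may assume that the ball $B_2$ of radius $2$ about $o$ is standard. Choose a compatible almost complex structure which is standard on $B_2$. We use the canonical spin$^c$ structure, with $\bs^+=\Lambda^{0,0}\oplus\Lambda^{0,2}$, and the canonical connection in $\det\bs^+$. Given a Hermitian line bundle $P$ over $O$ (in the orbifold sense) we take
\[E=\C\oplus P,\qquad L=P^{-1}.\]
Let $\zeta=q(1\otimes v)$, where $1\in\Lambda^{0,0}$ and $v$ is any unit vector. This is a constant multiple of $i\omega$, characterized by $\la\gamma,\zeta\ra=-i\Lambda_\omega\gamma$.

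Given a connection in $P$ and a number $r>0$, the \emph{canonical configuration} consists of the induced connections in $\su(E)$ and $L$ and the spinors
\[\Phi=\sqrt r\,(1,0)\in\Lambda^{0,0}\otimes(\C\oplus P),\qquad\Psi=\sqrt r\,(0,1)\in\Lambda^{0,0}\otimes(P^{-1}\oplus\C).\]

\begin{prop}\label{taubes}
If $c_1(P)\cdot[\omega]$ exceeds a constant depending only on $(O,\omega)$, then one can choose $r$, a connection in $P$ and a perturbation $h$ such that the following hold:
\begin{enumerate}
\item[\rm(i)] Over the unit ball $B_1$ the connection in $P$ is flat and $h=(0,-r\zeta,0)$.
\item[\rm(ii)] The canonical configuration is a monopole. Any monopole over $O$, in bundles which agree with $E$ and $L$ outside a finite set, is isomorphic to it.
\item[\rm(iii)] Every smooth solution of the linearized equations at the canonical monopole is tangent to the gauge orbit.
\end{enumerate}
\end{prop}

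\begin{proof}
We follow the plan of Taubes' proof \cite{Ta} for the Seiberg--Witten equations.

\medskip\noindent{\bf Step 1: The connection in $P$.}
Write $c_1(P)=t[\omega]+y$ with $y\cdot[\omega]=0$ and $t>0$. Replacing the K\"ahler potential on $B_2$ by a suitable convex function of $|z|^2$, we get a form $\omega_0$ cohomologous to $\omega$. It vanishes on $B_1$, is a non-negative $(1,1)$--form on $B_2$, and equals $\omega$ outside $B_2$.

Let $\gamma_0$ represent $y$ and have compact support in $O\setminus\overline B_2$. Since $\int\gamma_0\wedge\omega=0$, we can write $\gamma_0\wedge\omega=d(\alpha\wedge\omega)$ for a $1$--form $\alpha$ with compact support in $O\setminus\overline B_2$. Choose a connection in $P$ with Chern form $t\omega_0+\gamma_0-d\alpha$, and set
\[f=\tfrac12F_P,\qquad\tau=-\la f,\zeta\ra.\]
Then $\tau\ge0$, we have $\tau=2\pi t$ outside $B_2$, and $|f^+|\le C_P\,\tau$ everywhere for some constant $C_P$.

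\medskip\noindent{\bf Step 2: An integral identity.}
For any configuration in bundles as in (ii), put
\[F=(F_A,F_B+f),\qquad\nu=(\mu(\Theta),q(\Psi)-r\zeta).\]
Let $\beta$ be the $\Lambda^{0,2}$ component of $\Theta$. In this proof $\nabla$ denotes the connection in $V^+$ obtained by projecting onto the $\Lambda^{0,0}$ and $\Lambda^{0,2}$ summands. The Weitzenb\"ock formula for $D=\sqrt2(\bar\partial+\bar\partial^*)$ on an almost K\"ahler manifold reads
\[\int|D\Theta|^2=\int\Big(|\nabla\Theta|^2+\la F_A,\mu(\Theta)\ra+\la f,q(\Phi)\ra+\la F_B+f,q(\Psi)\ra+\mathcal E\Big).\]
The term $\mathcal E$ comes from the Nijenhuis tensor and the curvature of $\Lambda^{0,2}$, and is bounded by a multiple of $|\beta||\nabla\Theta|+|\beta|^2$. Thus $\mathcal E=0$ on $B_2$ and $|\mathcal E|\le\frac12|\nabla\Theta|^2+C_1|\beta|^2$, where $C_1>0$ depends only on the almost K\"ahler structure. Our assumption on $P$ is that $2\pi t\ge4C_1$.

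The form $F_B+2f$ is exact, so it is $L^2$--orthogonal to $\zeta$. Therefore
\begin{equation}\label{ident}
\int|D\Theta|^2=\int\Big(|\nabla\Theta|^2+\la F^+,\nu\ra+\la f,q(\Phi)-r\zeta\ra+\mathcal E\Big).
\end{equation}

\medskip\noindent{\bf Step 3: The perturbation.}
Let $Z_\pm$ be as in Lemma~\ref{alg}. The orbit $Z_+$ consists of the pairs $(1\otimes v_1,1\otimes v_2)$ with $v_1,v_2$ orthonormal. On $Z_+$ the function $q(\Phi)-\zeta$ vanishes, and $Z_+$ is cut out transversely. So we can find an invariant cut-off function $\chi$, equal to $1$ near $Z_+$, and an equivariant map $\varphi\colon V^+\to\Lambda^+\otimes\g$, both supported close to $Z_+$, such that
\[\big\la\varphi(\Theta),(\mu(\Theta),q(\Psi)-\zeta)\big\ra=-\chi(\Theta)\la f,q(\Phi)-\zeta\ra.\]
We can take $\varphi$ to depend linearly on $f$. From now on $\chi$ and $\varphi$ are evaluated at $\Theta/\sqrt r$, so that
\begin{equation}\label{phi}
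\la\varphi,\nu\ra=-\chi\la f,q(\Phi)-r\zeta\ra.
\end{equation}
Define $h$ by requiring that \eqref{eqs} take the form
\[D\Theta=0,\qquad F^+=Q(\Theta):=(\kappa\mu,q(\Psi)-r\zeta)+\varphi.\]
Then (P1), (P2) and (i) hold. Set
\[U=\la Q,\nu\ra+\la f,q(\Phi)-r\zeta\ra=\kappa|\mu|^2+|q(\Psi)-r\zeta|^2+(1-\chi)\la f,q(\Phi)-r\zeta\ra.\]
We claim that if $r$ is large then $U\ge\frac12\tau|\beta|^2$, and that at points where $\tau>0$ the function $U$ vanishes only on $\sqrt rZ_+$.

The first two terms of $U$ vanish simultaneously only on $\sqrt r(Z_+\cup Z_-\cup Z_0)$, where $Z_0=\Xi\cap\{q(\Psi)=\zeta\}$. We choose small neighbourhoods of $Z_+$, $Z_-$ and $Z_0$, independent of $r$, and distinguish three cases for $\Theta/\sqrt r$.
\begin{itemize}
\item Near $Z_+$ we have $\kappa=\chi=1$, so $U=|\nu|^2\ge cr|\beta|^2$.
\item On $Z_-$ and on $Z_0$ one has $\la f,q(\Phi)-r\zeta\ra=\tau|\Theta|^2$. Since $|f^+|\le C_P\tau$, it follows that $U\ge\frac12\tau|\Theta|^2$ near these sets.
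\item Elsewhere the first two terms of $U$ are at least $c(r+|\Theta|^2)^2$ for all $r\ge1$, by \eqref{coercive} and the monotonicity of $\kappa$. The last term is $O(r+|\Theta|^2)$.
\end{itemize}
This proves the claim. It follows that $C_1|\beta|^2\le\frac12U$ outside $B_2$, and \eqref{ident} gives, for every configuration,
\begin{equation}\label{keyineq}
\int\Big(|D\Theta|^2-\la F^+-Q(\Theta),\nu\ra\Big)\ge\frac12\int\big(|\nabla\Theta|^2+U\big).
\end{equation}

\medskip\noindent{\bf Step 4: Conclusion.}
For a monopole the left side of \eqref{keyineq} is zero. Hence $\Theta$ is parallel and lies in $\sqrt rZ_+$ at some point, and so at every point. Its two components then define an isomorphism with the canonical configuration.

Conversely, the canonical spinor is parallel and satisfies $D\Theta=0$. It is annihilated by the curvature of the twisting bundles, so at this spinor $\la F^+,d\nu\ra+\la f,d(q(\Phi))\ra=0$, where $d$ is the fibre derivative. Differentiating \eqref{phi} gives the same equation with $\varphi$ in place of $F^+$. As $d\nu$ is surjective, $F^+=\varphi=Q(\Theta)$. This proves (ii).

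For (iii) let $(a,\theta)$ solve the linearized equations, and apply \eqref{keyineq} to the canonical monopole plus $s(a,\theta)$. The left side is $O(s^3)$ as $s\to0$. Since $U=|\nu|^2$ near $\sqrt rZ_+$, the first variations of $\nu$ and of $\nabla\Theta$ vanish. The former means that $\theta=\xi\Theta$ for a section $\xi$ of $\g$. After subtracting the infinitesimal action of $\xi$ we have $\theta=0$, hence $a\Theta=0$, hence $a=0$.
\end{proof}

\section{Neck-stretching}\label{sec:neck}

In this section we prove Theorem~\ref{nonvan}. The gluing argument follows the general scheme of \cite[Chapter~4]{Do}.

\subsection{The datum and the parameters}

The line bundle over $X_i\setminus S_i$ with Chern class $y_i$ extends to a line bundle over $O_i$ with non-trivial isotropy at $o_i$. Its rational Chern class is $P_i$, and we denote the bundle by $P_i$ as well. Assuming that $P_i\cdot[\omega_i]$ is large, we apply Proposition~\ref{taubes} to it. Let $\Theta_i=(\Phi_i,\Psi_i)$ be the canonical spinor, and set $O_i^\circ=O_i\setminus o_i$.

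Let $N=(\R\times\RP)\#k\bCP$. By \cite{GL} it has a metric $g_N$ of positive scalar curvature $s_N$ which is the product with the round metric for $|t|\ge1$. Here $t$ is the $\R$ coordinate, extended smoothly over the middle with $|t|\le1$. Set $N_T=\{|t|\le T\}$, so that
\[X=(O_1\setminus B_1)\cup N_T\cup(O_2\setminus B_1).\]
We identify $\{-T\le t\le-1\}$ with a part of $O_1^\circ$, and $\{1\le t\le T\}$ with a part of $O_2^\circ$, in such a way that the radial coordinate is $e^{|t|-T}$.

Fix $M>0$ so large that $\rho_N=2\cosh t+M$ satisfies $(6\Delta+s_N)\rho_N\ge0$. Then $\rho_N^2g_N$ has non-negative scalar curvature. Let $\rho=e^{-T}\rho_N$ on $N_{T-1}$, and interpolate with a fixed cut-off so that $\rho=e^{|t|-T}$ near $|t|=T$. The metric $\rho^2g_N$ fits together with those of the $O_i$ to give a metric $g_T$ on $X$. Its scalar curvature is bounded below uniformly in $T$.

Let $I$ be the flat line bundle over $N$ with holonomy $-1$. Both $P_i$ restrict to $I$ on the neck. The canonical spin structure of $(\C^2\setminus0)/\pm1$ is the one for which $-1$ acts trivially on positive spinors and non-trivially on negative spinors. Since the links are identified by a reflection, the canonical spin structures of $O_1$ and $O_2$ differ by $I$ on $\RP$. We can therefore define $\fd$ as follows:
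\[\begin{array}{c|ccc}
&O_1\setminus B_1&N_T&O_2\setminus B_1\\ \hline
\bs&\text{canonical}&\bs_N&\text{canonical}\otimes P_2\\
E&\C\oplus P_1&\C\oplus I&\C\oplus P_2^{-1}\\
L&P_1^{-1}&I\otimes H^{-1}&P_2^{-1}.
\end{array}\]
Here $c_1(H)=e$, and $\bs_N$ has determinant $H$ and agrees on the cylinder with the spin structure of $O_1$. Over $O_2$ the bundles $V^\pm$ and $\g$ are those of Section~\ref{sec:orb}, with the two summands of $E$ interchanged.

The classes $\lambda,\ell,p$ are as stated in the theorem. From $K_i^2=\sigma(X_i)+4+4b^+(X_i)$ and \eqref{betti} we get $K^2-\sigma(X_0)=4b^++6$, where $b^+=b^+(X)$ is even. Also $P_i^2=y_i^2+\frac12$. Hence
\begin{equation}\label{nn}
n=b^++2+\tfrac12\sum_i(y_i^2-K_i\cdot y_i),\qquad n'=b^++2+\tfrac12\sum_i(y_i^2+K_i\cdot y_i),
\end{equation}
and $d=2$. The class $K_i$ is even, so $n'$ is even by (B). We have $\lambda+\ell=-K\in2\Gamma$, whereas $\lambda$ restricts to the generator of $H^2(\RP;\Z)$. Thus (A1) and (A3) hold. None of this used the size of $P_i\cdot[\omega_i]$.

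Because $N$ is negative definite, $H$ has an anti-self-dual connection which approaches the trivial one at the rate $e^{-2|t|}$. Cut it off in the region $T-1\le|t|\le T$. Together with the connections over the $O_i$ this defines the connection in $\mathcal L$ and reference connections $A_T,B_T$. Note that $A_T$ is flat on $N_T$.

Let $\beta_T$ be a translate of a fixed cut-off function, vanishing on $N_{T/2-1}$ and equal to $1$ outside $N_{T/2}$. The perturbation on $X$ is $\beta_T$ times the perturbations of Proposition~\ref{taubes}. Measured with $g_T$, the form $F_{\mathcal L}^+$ and the quantities in (P1) are bounded uniformly in $T$.

The diagonal torus $\T\subset G$ acts by gauge transformations fixing $A_T$ and $B_T$. Its Lie algebra $\ft$ is the space of parallel sections of $\g$ over $\RP$. We identify $\T$ with $\U(1)^2$ through its action on $(\Phi_1,\Psi_1)$. For $z=(z_1,z_2)$ in the closed bidisc $\D\supset\T$ set
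\[u_z=\Big(A_T,\ B_T,\ \beta_T\cdot(z_1\Phi_1,z_2\Psi_1)+\beta_T\Theta_2\Big),\]
where the first spinor term is supported on the side of $O_1$ and the second on the side of $O_2$.

\subsection{The linear theory}

Extend $\rho$ to a positive function on $X$ which is independent of $T$ outside $N_T$, and put $\hat g=\rho^{-2}g_T$. We measure forms with $\hat g$, use $\hat\Theta=\rho\Theta$ as the spinor variable, and multiply the Dirac equation by $\rho^2$. On $N_T$ the equations become
\begin{equation}\label{neckeq}
(F_A^+,F_B^+)=m(\hat\Theta)+(0,h_1),\qquad\big(D_{g_N}+\tfrac12d\log\rho\big)\hat\Theta=0.
\end{equation}
Here $h_1=O(\rho^2)$. The map $m$ vanishes to second order at $0$, and its second fibre derivative is bounded uniformly in $T$.

Let $0<\eps<1$ be a small constant, to be fixed in Lemma~\ref{conv}. For variations $v=(a,\hat\theta)$ of a configuration, where $a\in\Omega^1(\g)$, we use the norm $\|v\|=\|\rho^{-\eps}v\|_{L^5_1(\hat g)}$. On the target we use the corresponding weighted $L^5$ norm. The same norms are used on $O_i^\circ$, with $\rho$ equal to the radius on $B_1$. On $N$ the weight is $\rho_N^{-\eps}$. For sections $\xi$ of $\g$ we use the norm $\|d\xi\|+\|\xi\|_\infty$, where $d$ is coupled to the reference connection. The Sobolev embedding and multiplication constants of these norms are independent of $T$.

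Let $\psi$ be a function which equals $t$ on $N_{T-1}$ and is locally constant outside $N_T$, with a fixed profile in between. Set
\[\delta a=e^{-\psi}d^*(e^\psi a),\]
the adjoint being taken with respect to $\hat g$. Let $R$ be the pointwise adjoint of $\xi\mapsto\xi\Theta_2$, multiplied by a non-negative bump function supported in $O_2\setminus B_1$. For a configuration $((A_T,B_T)+a,\Theta)$ our gauge condition is
\begin{equation}\label{gauge}
-\delta a+R(\Theta-\Theta_2)=0.
\end{equation}
The composite of its linearization with the infinitesimal action at $u_z$ is
\[\square\xi=\delta d\xi+R(\xi\Theta_2),\]
independently of $z$.

Let $\mathcal F$ be the map given by \eqref{eqs} and \eqref{gauge}, and $\mathcal D_{T,z}$ its derivative at $u_z$. This is an elliptic operator of index $d=2$. As $T\to\infty$ its coefficients converge over compact subsets of $O_1^\circ$, $N$ and $O_2^\circ$. We denote the limit over $O_1^\circ$ by $\mathcal D_z$.

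\begin{lemma}\label{scalar}
Let $\xi$ be a section of $\g$ over $O_1^\circ$, $N$ or $O_2^\circ$ such that $\square\xi=0$ and $d\xi$ decays exponentially along the ends. Then $\xi\in\ft$, and in the last case $\xi=0$.
\end{lemma}

\begin{proof}
Along each end, $\xi$ converges to an element of $\ft$. Over $O_1^\circ$ and $N$ we have $R=0$, so $\delta d|\xi|^2\le0$, and we may subtract a constant in $\ft$ from $\xi$.

Over $O_1^\circ$ subtract the limit and apply the maximum principle.

Over $N$ subtract the limit at $t=+\infty$. On the cylinder $\delta d(e^{-t})=0$. Comparison with small multiples of $e^{-t}$ shows that on $\{t\le-1\}$ the bounded function $|\xi|^2$ does not exceed its maximum on $\{t=-1\}$. Hence it attains its supremum on $N$, and so it vanishes.

On the end of $O_2^\circ$ the function $e^\psi$ decays. We can therefore integrate by parts in $\int e^\psi\la\square\xi,\xi\ra=0$. This gives $d\xi=0$, and $\xi\Theta_2=0$ on an open set, hence $\xi=0$.
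\end{proof}

On the cylindrical parts, the operators above are asymptotic to translation invariant ones, namely the sum of $(-\delta,d^+)$ and $D_{g_N}\pm\frac12dt$. Their indicial roots can be read off on $S^3$. For spinors they lie in $\pm\frac12+\{\pm\frac32,\pm\frac52,\dots\}$. For coexact $1$--forms they are integers of absolute value at least $2$. The form $dt$ gives the root $-1$. An eigenvalue $l\ge3$ of the Laplacian on functions gives the roots of $x^2+x=l$. Thus all roots are real and none lies in $(-1,1)$. So the model operators are invertible on our weighted spaces, and $\mathcal D_z$ is Fredholm \cite{LM}.

\begin{lemma}\label{kernels}
The limit operators over $N$ and $O_2^\circ$ are injective. For $z\in\T$ the kernel of $\mathcal D_z$ is spanned by the spinors $(iz_1\Phi_1,0)$ and $(0,iz_2\Psi_1)$.
\end{lemma}

\begin{proof}
Let $(a,\rho\theta)$ lie in the kernel over $O_i^\circ$. In the orbifold metric $|a|+|\theta|=O(\rho^{\eps-1})$. So $(a,\theta)$ lies in $L^s$ for some $s>4$ and solves the linearized equations weakly over $O_i$. Subtracting the infinitesimal action of an $L^s_1$ section of $\g$, we can achieve Coulomb gauge for the orbifold metric, and the solution is then smooth. By Proposition~\ref{taubes}~(iii) the original pair is the infinitesimal action of some $\xi$. Now apply Lemma~\ref{scalar}.

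Over $N$ the operator decouples. The spinor $\theta=\hat\theta/\rho_N$ tends to zero at infinity and is harmonic for the metric $\rho_N^2g_N$. The scalar curvature is non-negative and the twisting curvatures are anti-self-dual. Hence $|\theta|^2$ is subharmonic and $\theta=0$. The form $a$ decays exponentially, as there are no indicial roots in $(-1,1)$. So $d^+a=0$ implies $da=0$ by Stokes' theorem. Since $\pi_1N$ is finite we have $a=d\xi$, and Lemma~\ref{scalar} gives $a=0$.
\end{proof}

\begin{lemma}\label{loc}
\begin{enumerate}
\item[\rm(i)] Along a sequence $T\to\infty$ let $z_T\to z$ in $\D$, and let $\|v_T\|$ be bounded. Suppose $\mathcal D_{T,z_T}v_T\to y$ in norm, where $y$ has compact support in $O_1^\circ$. Then there is a $v$ with $\mathcal D_zv=y$ such that $\|v_T-\beta_Tv\|\to0$ along a subsequence.
\item[\rm(ii)] For large $T$ the operator $\square$ over $X$ has an inverse which is bounded uniformly in $T$.
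\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $t_0$. On $t_0\le|t|\le T-t_0$ the operator is a small perturbation of an invertible model. Using cut-off functions and interior elliptic estimates we obtain
\begin{equation}\label{apriori}
\|v\|\le C\big(\|\mathcal D_{T,z}v\|+\|\rho^{-\eps}v\|_{L^5(W)}\big).
\end{equation}
Here $W$ is the union of fixed compact subsets of $O_1^\circ$, $N$ and $O_2^\circ$, and $C$ is independent of $T$ and $z$. The same estimate holds for the operator $(-\delta,d^+)$.

(i) Pass to a subsequence such that $v_T$ converges weakly over compact subsets of the $O_i^\circ$, and $e^{\eps T}v_T$ does so over $N$. The limit $v$ over $O_1^\circ$ satisfies $\mathcal D_zv=y$. The other two limits vanish by Lemma~\ref{kernels}. Now apply \eqref{apriori} to $v_T-\beta_Tv$ and use the Rellich lemma.

(ii) The index is zero, so it suffices to exclude a sequence $\xi_T$ of norm $1$ with $\square\xi_T\to0$. By Lemma~\ref{scalar}, a subsequence converges to an element of $\ft$ over $O_1^\circ$ and to $0$ over $O_2^\circ$. Hence $a_T=d\xi_T$ satisfies
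\[\delta a_T=\square\xi_T-R(\xi_T\Theta_2)\to0,\qquad d^+a_T=[F_{A_T}^+,\xi_T]\to0.\]
The limit of $e^{\eps T}a_T$ over $N$ vanishes by Lemma~\ref{kernels}. So the estimate gives $\|a_T\|\to0$. Since $\xi_T\to0$ over $O_2\setminus B_1$, it follows that $\|\xi_T\|_\infty\to0$, a contradiction.
\end{proof}

\subsection{Convergence over the neck}

\begin{lemma}\label{conv}
If $\eps$ is sufficiently small then the following holds. Along a sequence $T\to\infty$ let $u_T$ be a monopole for $\fd_{j(T)}$, where $j(T)\ge0$. Then, after passing to a subsequence and applying gauge transformations, $j(T)=0$ and $\|u_T-u_z\|\to0$ for some $z\in\T$.
\end{lemma}

\begin{proof}
Write $u_T=(A,B_T+b,\Theta)$. By \eqref{weitz}, the quantities $\Theta$, $F_A^+$ and $d^+b$ are bounded pointwise with respect to $g_T$, uniformly in $T$. Hence $j(T)$, $\|F_A\|_2$ and $\|db\|_2$ are bounded. As in Proposition~\ref{compact}, a subsequence converges over each $O_i$ away from a finite set. The limit extends to a monopole over $O_i$; at $o_i$ one removes the singularity in the double cover. By Proposition~\ref{taubes}~(ii) the limit is the canonical monopole.

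The $g_T$--volume of $N_{T-R}$ is small when $R$ is large. Hence $\|F_A^+\|_2^2$ converges to the sum of the corresponding integrals of the two limits. The Chern--Weil integrals of the limits add up to $P_1^2+P_2^2=p$. By Fatou's lemma for $F_A^-$ we get $p+4j(T)\le p$ for large $T$. So $j(T)=0$ and no energy is lost. In particular there are no concentration points. Similarly, $\|db\|_2^2=2\|d^+b\|_2^2\to0$. Set
\[\Omega=(F_A,db),\qquad J(s)=\int_{N_s}|\Omega|^2.\]
We have shown that $J(T-R)$ is as small as we like if first $R$ and then $T$ are large.

From now on we use the metric $g_N$, for which $\hat\Theta=O(\rho)$ and $\Omega^+=O(\rho^2)$. Apply elliptic estimates to \eqref{neckeq} in local Coulomb gauges. On every piece of $N_{T-R-1}$ of unit size this gives
\begin{equation}\label{epsreg}
\|\Omega\|_{L^5_1}\le C(\|\Omega\|_{L^2}+\rho),
\end{equation}
where the $L^2$ norm is taken over a slightly larger piece. Thus on each slice $\{t=\pm s\}$ the connection is close to a flat one.

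Flat connections over $\RP$ have no first cohomology. So the Chern--Simons invariant of the slice differs from that of a flat connection by at most a constant times the square of the $L^2$ norm of its curvature. The Chern--Simons invariants of the two slices compute $\int_{N_s}(|\Omega^-|^2-|\Omega^+|^2)$ modulo a discrete group. Since all these quantities are small, we obtain
\[J(s)\le C_0J'(s)+Ce^{-4(T-s)}\qquad\text{for }1\le s\le T-R-1,\]
where $C_0$ is universal. Integrating this inequality gives $J(s)\le Ce^{-2c(T-s)}$ for a universal $c\in(0,1)$. By \eqref{epsreg} we have $\Omega=O(\rho^c)$ in the local $L^5_1$ norms. We fix $\eps<c$.

Over $N_2$ the bundle $\su(E)$ has only one flat connection up to gauge, and the first cohomology with coefficients in $\g$ vanishes. Hence there is a gauge over $N_2$ in which $a=(A-A_T,b)$ is $O(\rho^c)$ in $L^5_2$. Extend it to a temporal gauge on the two cylinders. Integrating $\Omega$ outwards, we find that $a=O(\rho^c)$ in the local $L^5_1$ norms on $N_{T-R-1}$.

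Let $R_T\to\infty$ so slowly that outside $N_{T-R_T-1}$ the monopole, in suitable gauges, differs from the canonical ones by a term tending to zero in the weighted norm, and by $O(\rho^c)$ on the bands $T-R_T-1\le|t|\le T-R_T$. On each band, the transition function to the gauge on the neck is then within $O(\rho^c)$ of an element of $\T$. Rotate the two outer gauges by these elements and patch with a cut-off function. Finally apply a global element of $\T$ to undo the rotation over $O_2$, and pass to a subsequence for which the remaining rotation converges to some $z$. The weighted norm of $u_T-u_z$ over $N_{T-R_T}$ is $O(e^{-(c-\eps)R_T})$, and over the complement it tends to zero by construction.
\end{proof}

\subsection{The moduli space}

Let $\Pi(\Theta)\in\C^2$ be the pair of Hermitian $L^2$ products of $\Phi$ with $\chi_1\Phi_1$ and of $\Psi$ with $\chi_1\Psi_1$. Here $\chi_1$ is a bump function in $O_1\setminus B_1$, normalized so that $\Pi(u_z)=z$. For $z\in\T$ set $\Pi_z=\operatorname{Im}(z^{-1}\Pi)$, a real linear map to $\R^2$.

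\begin{prop}\label{torus}
For large $T$ the parameters are regular, and there is a diffeomorphism $\T\to M(\fd)$ of the form $z\mapsto[u_z+v_z]$. Here $\Pi_zv_z=0$, and $\sup_z\|v_z\|\to0$ as $T\to\infty$.
\end{prop}

\begin{proof}
Let $z\in\T$. By Lemmas~\ref{kernels} and \ref{loc}~(i), the operator $(\Pi_z,\mathcal D_{T,z})$ is bounded below uniformly for large $T$. It has index zero, so it has a uniformly bounded inverse. The error caused by the cut-offs satisfies $\|\mathcal F(u_z)\|=O(e^{-(1-\eps)T/2})$. By \eqref{neckeq} the derivative of $\mathcal F$ is uniformly Lipschitz near $u_z$.

The contraction principle now gives an $\eta>0$, independent of $T$, such that for large $T$ there is exactly one $v_z$ with
\[\|v_z\|\le\eta,\qquad\Pi_zv_z=0,\qquad\mathcal F(u_z+v_z)=0.\]
It depends smoothly on $z$ and tends to zero as $T\to\infty$. The linearization at $u_z+v_z$ is surjective. The two components of $\Pi(u_z+v_z)$ have the same arguments as those of $z$, so $z\mapsto u_z+v_z$ is an embedding.

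By Lemma~\ref{loc}~(ii) and the inverse function theorem, any configuration close to $u_z$ is brought into the gauge \eqref{gauge} by a unique gauge transformation close to $1$. The constants here are independent of $T$. Together with Lemma~\ref{conv} this shows that for large $T$ there are no monopoles with $j\ge1$, and that every monopole for $\fd$ is equivalent to some $u_z+v_z$.

Finally, suppose that $\gamma\in\mathcal G$ takes $u_z+v_z$ to $u_{z'}+v_{z'}$. Then $\|d\gamma\|$ is small. Also $\gamma$ nearly fixes $\Theta_2$, so it is close to $1$ over $O_2\setminus B_1$, and hence everywhere. By the uniqueness just stated $\gamma=1$, and so $z=z'$.
\end{proof}

\subsection{The spin structure}

The spin structure on a $2$--torus defined by a translation invariant framing has Arf invariant $1$. Hence the next proposition completes the proof of Theorem~\ref{nonvan}.

\begin{prop}
For large $T$, the spin structure on $M(\fd)\cong\T$ is the one defined by an invariant framing.
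\end{prop}

\begin{proof}
Consider the family formed by the segments from $u_z+v_z$ to $u_z$ for $z\in\T$, and by the $u_z$ for $z\in\D$. It gives a null-homotopy of $M(\fd)\to\mathcal B$. By Lemma~\ref{loc}~(ii) and Subsection~\ref{subsec:index}, we can compute $\Ind$ over this family using the gauge condition \eqref{gauge}. Up to positive factors, the invariant framing is given by the isomorphism $\Pi_z$ from the kernel to $\R^2$. This remains an isomorphism along the segments. So we must compare it, over $\T$, with a trivialization of the index bundle of $\{\mathcal D_{T,z}\}_{z\in\D}$.

The family $\{\mathcal D_z\}$ over $O_1^\circ$ is $\T$--equivariant, where $\T$ acts on $\D$ by rotation. Choose a finite-dimensional $\T$--invariant space $Y$ of compactly supported sections which spans the cokernel of $\mathcal D_z$ for every $z\in\D$. Set
\[\mathcal H_z=\mathcal D_z^{-1}(Y),\qquad\mathcal H_{T,z}=\mathcal D_{T,z}^{-1}(Y).\]
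Lemma~\ref{kernels} gives $\ind\mathcal D_z\le2$, so
\[\dim\mathcal H_z\le2+\dim Y\le\dim\mathcal H_{T,z}.\]
Map $\mathcal H_{T,z}$ to $\mathcal H_z$ by $L^2$ projection over a fixed, large compact subset of $O_1^\circ$. By Lemma~\ref{loc}~(i) this map is injective for large $T$ and all $z$, so it is an isomorphism. Consequently the index bundle of $\{\mathcal D_{T,z}\}$ is $\mathcal H-Y$, and $\mathcal D_z$ is surjective for $z\in\T$. By the same lemma, as $T\to\infty$ our framing converges to
\[\phi_z=(\Pi_z,\mathcal D_z)\colon\mathcal H_z\to\R^2\oplus Y,\qquad z\in\T.\]

Radial parallel transport for an invariant connection gives an equivariant trivialization $\mathcal H\cong\D\times\mathcal H_0$. In this trivialization the equivariance of $\phi$ says that
\[\phi_z=(1\oplus z|_Y)\circ\phi_{(1,1)}\circ(z|_{\mathcal H_0})^{-1}.\]
Hence on any circle subgroup of $\T$, the class of $\phi$ in $\pi_1(\mathrm{SO})=\Z/2$ is the sum of the weights of the virtual representation $\mathcal H_0-Y=\ind_\T\mathcal D_0$. It remains to show that this sum is even.

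The operator $\mathcal D_0$ is the direct sum of $(-\delta,d^+)$ and the two Dirac operators. All weights on $\g$ are even. The kernels and cokernels of the Dirac operators consist of harmonic spinors over $O_1^\circ$ which in the orbifold metric are $O(\rho^{\eps-1})$ and $O(\rho^{-2-\eps})$ respectively. Such singularities are removable, and conversely smooth spinors lie in the relevant weighted spaces. So their indices are the orbifold indices
\[n_1=\ind D_\C+\ind D_{P_1},\qquad n_1'=\ind D_\C+\ind D_{P_1^{-1}}.\]
For the diagonal circle in $\SU(2)$ the sum of the weights is $n_1+n_1'$ modulo $2$, and for the factor $\U(1)$ it is $n_1'$.

In Kawasaki's index formula \cite{Ka}, the singular point contributes $\frac18$ for a line bundle with trivial isotropy and $-\frac18$ otherwise. Therefore
\[\ind D_{P_1^{\pm1}}-\ind D_\C=\tfrac12(P_1^2\mp K_1\cdot P_1)-\tfrac14=\tfrac12(y_1^2\mp K_1\cdot y_1).\]
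By (B), both $n_1$ and $n_1'$ are even.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proofs}

\begin{prop}\label{infinite}
Let $X^{(m)}$, $m=1,2,\dots$, be manifolds constructed as in Subsection~\ref{intro:sums}. Suppose that for $X^{(m)}$ the class $K_1$ is non-zero and divisible by $m$. Then the $X^{(m)}$ represent infinitely many diffeomorphism types.
\end{prop}

\begin{proof}
Otherwise infinitely many of them are oriented diffeomorphic to one manifold $X$. Its intersection form is odd and indefinite. So we can fix finitely many connected surfaces of square zero which span $H_2(X;\mathbb Q)$. Let $g$ be their largest genus.

Consider an $m$ with $X^{(m)}\cong X$. One of these surfaces, say $\Sigma$, has $K_1\cdot\Sigma\ne0$. Let $\alpha$ be its component in $H^2(X_0;\Z)$, and let $\nu\ge1$ be the divisibility of $\alpha$. Since $K_1/m\in\Gamma$,
\begin{equation}\label{lower}
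|K_1\cdot\Sigma|\ge m\nu.
\end{equation}
We will find $y_1,y_2$ satisfying all hypotheses of Theorem~\ref{nonvan} and such that $|\lambda\cdot\Sigma|\le4\nu$.

First we arrange (B). The class $S_i$ is primitive, so there is a $y$ with $y\cdot S_i=1$. The lattice $S_i^\perp$ has determinant $\pm2$ and rank at least $2$, so it contains $\gamma,\gamma'$ with $\gamma\cdot\gamma'$ odd. The values of $\frac12(y^2-K_i\cdot y)$ at $y$, $y+\gamma$, $y+\gamma'$ and $y+\gamma+\gamma'$ have odd sum. Hence one of them is even.

Condition (B) is preserved when an element of $2\Gamma$ is added to $P$. Because $2\Gamma\supset4H^2(X_0;\Z)$, we can arrange that $|\lambda\cdot\Sigma|\le4\nu$.

Perturb each $\omega_i$ so that its class is not a multiple of a rational class. Then $\alpha$, $[\omega_1]$ and $[\omega_2]$ are linearly independent. Since $b^+(X_0)>3$, there is a class of positive square orthogonal to all three. Therefore the open cone
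\[\{x\in\alpha^\perp:x^2>0,\ x\cdot[\omega_1]>0,\ x\cdot[\omega_2]>0\}\]
in the rational hyperplane $\alpha^\perp\subset H^2(X_0;\R)$ is non-empty. It thus contains some $x\in2\Gamma$. Adding a large multiple of $x$ to $P$ does not change $\lambda\cdot\Sigma$. It makes $P_i\cdot[\omega_i]$ and $p$ large, and by \eqref{nn} also $n$ and $n'$.

We have $\lambda+\ell=-K$, so Theorem~\ref{nonvan} and Proposition~\ref{genus} give
\[|(K_1+K_2)\cdot\Sigma|\le C(1+g+\nu)\]
for a universal constant $C$. The same argument with $-\omega_1$ in place of $\omega_1$ gives this bound for $-K_1+K_2$. By \eqref{lower} we conclude that $m\le C(2+g)$, which is absurd for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take an elliptic K3 surface with a fibre of type $I_3$. Let $X_1$ be obtained from it by a logarithmic transform of multiplicity $2m+1$ along a smooth fibre. This is a K\"ahler surface homeomorphic to K3, and its canonical class is $2m$ times the class of the multiple fibre; see \cite[Section~3.3]{GS}. Let $S_1$ be a component of the $I_3$ fibre. Another component is a sphere meeting $S_1$ once transversely, so $X_1\setminus S_1$ is simply connected.

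Fix $X_2$, $S_2$ and $k$, and let $m$ vary. By Freedman's theorem \cite{Fre} the resulting manifolds are all homeomorphic to the same $X_{a,b}$, where
\[a=b^+(X_2)+3,\qquad b=a+14-\sigma(X_2)+k.\]
By Proposition~\ref{infinite} this $X_{a,b}$ has infinitely many smooth structures.

(i) Let $X_2$ be the manifold $M_g$ of Lemma~\ref{blocks}. Then $a=2g+4$ and $b=a+30+k$, where $g\ge1$ and $k\ge0$ are arbitrary.

(ii) Reversing orientation if necessary, we may assume $a\le b$. For odd $a\ge9$, Baykur--Hamada \cite{BH} constructed infinitely many smooth structures on $X_{a,a}$, distinguished by their Seiberg--Witten invariants. The blow-up formula extends this to all $b\ge a$.

Now consider even $a$. There is a closed, simply connected, spin symplectic $4$--manifold $Z$ of positive signature which contains a symplectic torus of square zero with simply connected complement; see \cite[Section~4]{FHP}, or the earlier \cite{Pa}. Let $X_2$ be the symplectic sum of $M_g$ with three copies of $Z$ along tori. It is simply connected, and we can choose the gluing so that it is spin \cite[Proposition~1.2]{Go}. We have $\sigma(X_2)\ge32$, and $b^+(X_2)$ runs through all large odd numbers as $g$ varies. This covers all large even $a$ and all $b\ge a$.
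\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We may assume $a\le b$. By Theorem~\ref{main}~(ii) it suffices to treat all large $b$ for each fixed $a\ne0,2,4$. For even $a$ this is Theorem~\ref{main}~(i). For odd $a$ and $b\ge5a+4$, the blow-ups of simply connected elliptic surfaces with multiple fibres give infinitely many smooth structures on $X_{a,b}$ \cite{FM,GS}.
\end{proof}

\appendix
\section{Spin symplectic manifolds of signature $-16$}

Manifolds with the characteristic numbers below were constructed by Park--Szab\'o \cite{PS}. We give a construction in which the required surfaces are visible. The pattern of surgeries is similar to that of Fintushel--Park--Stern \cite{FPS}.

\begin{lemma}\label{blocks}
For every $g\ge1$ there is a closed, simply connected, spin symplectic $4$--manifold $M_g$ with $b^+=2g+1$ and $\sigma=-16$. It contains a symplectic sphere of square $-2$ and, disjoint from it, a symplectic torus of square zero.
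\end{lemma}

\begin{proof}
Let $M_1$ be an elliptic K3 surface with a section and a fibre of type $I_3$. Now let $g\ge2$. Let $\alpha_i,\beta_i$ be the standard curves on a surface $\Sigma_2$ of genus $2$, and $\gamma_j,\delta_j$ those on a surface $\Sigma_g$ of genus $g$. We call $\alpha_i$ dual to $\beta_i$, and $\gamma_j$ dual to $\delta_j$. Consider the Lagrangian torus $T_0=\alpha_1\times\gamma_1$ in $\Sigma_2\times\Sigma_g$, together with the following $2g+2$ tori, where $2\le j\le g$:
\[\begin{array}{l|cccccc}
\text{torus}&\alpha_1\times\delta_1&\alpha_2\times\delta_1&\beta_2\times\delta_1&\beta_1\times\gamma_2&\alpha_2\times\gamma_j&\alpha_2\times\delta_j\\
\text{direction}&\delta_1&\alpha_2&\beta_2&\beta_1&\gamma_j&\delta_j\\
\text{dual torus}&\beta_1\times\gamma_1&\beta_2\times\gamma_1&\alpha_2\times\gamma_1&\alpha_1\times\delta_2&\beta_2\times\delta_j&\beta_2\times\gamma_j.
\end{array}\]
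We use a different parallel copy of a curve each time it occurs. Then $T_0$ and the tori in the first row are disjoint, and each dual torus meets only its partner among them, in one point.

Perform a Luttinger surgery \cite{ADK} with coefficient $1$ on each torus of the first row, in the indicated direction. The torus $T_0$ is still homologically essential, having the dual $\beta_1\times\delta_1$. Perturb the symplectic form to make $T_0$ symplectic, and form the symplectic sum with $M_1$ along $T_0$ and a fibre \cite{Go}. By \cite[Proposition~1.2]{Go} we can choose the gluing so that the complement of the cores of the surgeries is spin. Call the result $M_g$. It has signature $-16$ and Euler characteristic $4g+20$, and it contains the required sphere and torus.

In the complement of the tori, all generic copies of a standard curve are freely homotopic. Indeed, as the point in the other factor moves, the only obstacles are distinct standard curves of that factor, and these do not separate it. The group $\pi_1M_g$ is normally generated by the standard curves and the meridians.

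The complement of a fibre in $M_1$ is simply connected, so $\alpha_1$, $\gamma_1$ and the meridian of $T_0$ are null-homotopic. Now read the table from left to right. In each column, one of the two curves on the dual torus is already known to be null-homotopic. The meridian is their commutator, so it is null-homotopic. The surgery then makes the direction curve null-homotopic. Hence $\pi_1M_g=1$, and $b^+=2g+1$.

The first homology group of the complement of the $2g+2$ cores is
\[H_1(\Sigma_2\times\Sigma_g)/\la\alpha_1,\gamma_1\ra\cong\Z^{2g+2}.\]
By duality this group is also the cokernel of the map $H_2(M_g)\to\Z^{2g+2}$ given by intersection with the cores. So that map is zero, and the cores are null-homologous. Since $w_2(M_g)$ is dual to a sum of cores, $M_g$ is spin.
\end{proof}

\end{document}
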